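\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\kk}{\Bbbk}
\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Gin}{\operatorname{Gin}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\pd}{\operatorname{pd}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Coro}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Remk}[Thm]{Remark}

\begin{document}

\title[Linear normality and a sharp $K_{p,2}$-theorem]{Linear normality of singular varieties and a sharp $K_{p,2}$-theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Zak, a smooth projective variety of codimension $e$ and dimension greater than $2e-2$ is linearly normal. We determine the exact threshold when arbitrary singularities are allowed. It is still $2e-2$ for $e\le 9$, and it is $\lfloor (e+2)^2/8\rfloor+1$ for $e\ge 10$. For algebraic sets that need not be irreducible it is $\lfloor (e+1)^2/4\rfloor$. From these thresholds we obtain the analogue of the vanishing in Green's $K_{p,1}$-theorem for the second row of the Betti table, with the optimal bound in every codimension. The proofs rest on a rigidity property of simplices inscribed in an algebraic set. We also show that no bound linear in $e$ holds for normal varieties with rational singularities.
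\end{abstract}

\keywords{linear normality, secant varieties, graded Betti numbers, generic initial ideals}
\subjclass[2020]{Primary: 14N05; Secondary: 13D02, 14M07, 14N07}
\maketitle
\tableofcontents

\section{Introduction}\label{sec_intro}

Let $\kk$ be an algebraically closed field of characteristic zero and let $R=\kk[x_0,\ldots,x_n]$. An \emph{algebraic set} is a reduced closed subscheme $X\subset\PP^n$, and a \emph{variety} is an irreducible algebraic set. Nothing is assumed about singularities. We write $\beta_{p,q}(X)=\dim_\kk\Tor^R_p(R/I_X,\kk)_{p+q}$, and we call $X$ \emph{linearly normal} if $H^1(\cI_X(1))=0$.

For a variety of codimension $e$, the row $q=1$ of the Betti table ends by column $e$. This is part of Green's $K_{p,1}$-theorem (\cite{G1}; see also \cite{NP,AH}). The row $q=2$ may run further, as in Figure \ref{fig_betti}. Ahn and Han call the $\beta_{p,2}$ with $p\ge e$ the \emph{tailing Betti numbers}. For $3$-regular schemes with their property $\mathrm{ND}(1)$, they proved in \cite{AH} that
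\begin{equation}\label{eq_AH}
\beta_{p,2}(X)=\sum_{t=p}^n\binom tp\,h^1(\cI_{X_t}(1))\qquad(p\ge e),
\end{equation}
where $X_t\subset\PP^t$ is a general linear section.

\begin{figure}[!htb]
\begin{tabular}{c|cccc|ccc|cc}
 &$0$&$1$&$\cdots$&$e$&$e+1$&$\cdots$&$\ell$&$\ell+1$&$\cdots$\\ \hline
$0$&$1$&$0$&$\cdots$&$0$&$0$&$\cdots$&$0$&$0$&$\cdots$\\
$1$&$0$&$*$&$\cdots$&$*$&$0$&$\cdots$&$0$&$0$&$\cdots$\\
$2$&$0$&$*$&$\cdots$&$*$&$*$&$\cdots$&$*$&$0$&$\cdots$
\end{tabular}
\caption{The top of the Betti table of a nondegenerate variety of codimension $e$. We determine the largest possible $\ell$.}
\label{fig_betti}
\end{figure}

How long can the tail be? Formula \eqref{eq_AH} ties this to a classical question: how large can the dimension of a variety of codimension $e$ be, if it is not linearly normal? For \emph{smooth} varieties Hartshorne \cite{H} conjectured, and Zak \cite{Z} proved, that the dimension is at most $2e-2$. Equality holds only for the projections of the four Severi varieties.

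Zak's proof uses his theorem on tangencies, whose conclusion weakens as the singular locus grows. Chiantini and Ciliberto \cite{CC} extended both theorems to singular varieties satisfying suitable regularity assumptions. On the side of syzygies, Ahn, Han and Kwak \cite{AHK} showed that $\ell\le e$ if the general zero-dimensional section lies on no quadric. For arbitrary algebraic sets, the estimates of Caviglia and De Stefani \cite[Theorem 4.7]{CD} bound $\ell$ by a doubly exponential function of the largest codimension of a component.

In this paper we answer both questions exactly, for all varieties and for all algebraic sets.

\medskip
{\bf The two thresholds\quad} The answers involve the following numbers.

\begin{Def}\label{def_nu}
For $e\ge 2$ put
\[
\nu(e)=\begin{cases}2e-2&\text{if } e\le 9,\\[2pt]
\left\lfloor (e+2)^2/8\right\rfloor+1&\text{if } e\ge 10,\end{cases}
\qquad\qquad \mu(e)=\left\lfloor (e+1)^2/4\right\rfloor .
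\]
\end{Def}

They compare with Zak's bound as follows.
\[
\begin{array}{c|cccccccccccc}
e&2&3&4&5&6&7&8&9&10&11&12&20\\ \hline
2e-2&2&4&6&8&10&12&14&16&18&20&22&38\\
\nu(e)&2&4&6&8&10&12&14&16&19&22&25&61\\
\mu(e)&2&4&6&9&12&16&20&25&30&36&42&110
\end{array}
\]

\medskip
{\bf Main results\quad} In each of the next three statements $e\ge 2$.

\begin{Thm}[Linear normality]\label{thm_A}\leavevmode
\begin{itemize}
\item[(a)] Every variety of codimension $e$ and dimension greater than $\nu(e)$ is linearly normal.
\item[(b)] If all components of an algebraic set $X\subset\PP^n$ have codimension at most $e$, and $n-e>\mu(e)$, then $X$ is linearly normal.
\item[(c)] Both bounds are optimal for every $e$. In codimension $e$ there are a variety of dimension $\nu(e)$, and an equidimensional algebraic set of dimension $\mu(e)$, which are not linearly normal.
\end{itemize}
\end{Thm}

So smoothness can be dropped from Zak's theorem exactly when $e\le 9$. The first counterexample is a $19$-fold in $\PP^{29}$. Normality does not restore the theorem. There are counterexamples with rational singularities for every $e\ge 11$, and their dimension can be of order $e^{3/2}$ (Example \ref{ex_normal}).

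\begin{Thm}[$K_{p,2}$-theorem]\label{thm_B}\leavevmode
\begin{itemize}
\item[(a)] If $X$ is a variety of codimension $e$, then $\beta_{p,2}(X)=0$ for all $p>e+\nu(e)$.
\item[(b)] If $X$ is an algebraic set whose components have codimension at most $e$, then $\beta_{p,2}(X)=0$ for all $p>e+\mu(e)$.
\item[(c)] Both bounds are optimal for every $e$.
\end{itemize}
\end{Thm}

There is no hypothesis on the regularity of $X$ here. In the setting of \cite{AH} the theorem bounds the length of the whole resolution.

\begin{Coro}\label{cor_C}
Let $X$ be a $3$-regular algebraic set whose components have codimension at most $e$. Then $\pd(R/I_X)\le e+\mu(e)$, and this is optimal for every $e$. If $X$ is a variety of codimension $e$, then $\pd(R/I_X)\le e+\nu(e)$, and this is optimal for $e\le 9$.
\end{Coro}

The method is as follows. If $X$ is not linearly normal, it is the isomorphic projection of some $Y\subset\PP^{n+1}$ from a point $o$ in the span of $Y$. We pass to the \emph{first} higher secant variety of $Y$ containing $o$, and move an inscribed simplex while keeping a hyperplane of its span fixed. In a complete family the simplex can only be translated and rescaled. It must therefore shrink to a point, and there it produces a Zariski tangent space that is too large. Hence the simplex is rigid, and both thresholds come from counting the conditions that make it so.

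Functions that are constant on complete families of secant \emph{lines} are the basis of Ran's approach to normality; see \cite{Br,LR} for proofs of Zak's theorem, or of a version of it, by secant lines. Forcing points to come together is in the spirit of Fulton--Hansen \cite{FH} and Gaffney--Lazarsfeld \cite{GL}. We use neither these results nor the theorem on tangencies.

Section \ref{sec_review} collects the standard facts that we need. Section \ref{sec_rigid} proves the rigidity statement and the dimension bounds. Section \ref{sec_main} deduces the main results and constructs the extremal examples.

\section{Secant varieties and generic initial ideals: A brief review}\label{sec_review}

{\bf Convention\quad} The following notation is fixed for the rest of the paper.
\begin{itemize}
\item (Linear spaces) $\PP(V)$ is the space of lines in $V$. For a linear subspace $\Lambda\subset\PP(V)$, $\widehat\Lambda\subset V$ is the corresponding vector subspace. Brackets $\langle\ \rangle$ denote linear span.
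\item (Secant varieties) For an algebraic set $Y\subset\PP(V)$, $S^mY$ is the closure of the union of the spans of $m$ points of $Y$. Thus $S^1Y=Y$, and $S^mY=\langle Y\rangle$ for large $m$. If $S^mY=S^{m+1}Y$, then the chain is constant from $m$ on.
\item (Tangent spaces) $\TT_yY\subset\PP(V)$ is the embedded \emph{Zariski} tangent space at $y\in Y$. It is cut out by the differentials at $y$ of the forms in $I_Y$. We put $\TT Y=\bigcup_{y\in Y}\TT_yY$. This set contains $Y$, and it is closed because $Y$ is complete.
\item (Linear sections) For $X\subset\PP^n$, $X_t\subset\PP^t$ is the section of $X$ by the $t$-dimensional member of a general flag. Its ideal and ideal sheaf are taken in $\PP^t$.
\item (Generic initial ideals) $\Gin$ refers to the reverse lexicographic order. For a monomial $T$, $\max(T)$ is the largest index of a variable dividing $T$.
\end{itemize}

The first lemma is classical and goes back to Terracini and Palatini.

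\begin{Lem}\label{lem_terracini}
Let $Y\subset\PP(V)$ be a variety, and put $s_m=\dim S^mY+1$ and $\delta_m=s_m-s_{m-1}$.
\begin{itemize}
\item[(a)] The sum of the affine tangent spaces at $m$ general points of $Y$ has dimension $s_m$.
\item[(b)] If $m\ge 2$ and $S^mY\ne\langle Y\rangle$, then $\delta_m\ge 2$.
\end{itemize}
\end{Lem}

\begin{proof}
Part (a) is Terracini's lemma; see \cite[Chapter II]{Z}. In (b), certainly $\delta_m\ge1$. Suppose $\delta_m=1$, and let $W$ be the sum of the affine tangent spaces at $m-1$ general points. By (a), the projection of $Y$ from $\PP(W)$ has zero differential at a general point, so it is constant. Then $Y$ spans a vector subspace of dimension at most $s_{m-1}+1=s_m$. Hence $S^mY=\langle Y\rangle$, a contradiction.
\end{proof}

\begin{Thm}[{\cite{BS,EK,G2}}]\label{thm_gin}
Let $X\subset\PP^n$ be a closed subscheme with saturated ideal $I_X$, and let $J=\Gin(I_X)$.
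\begin{itemize}
\item[(a)] $\beta_{p,q}(X)\le\sum_T\binom{\max(T)}{p-1}$ for $p\ge1$, where $T$ runs over the minimal monomial generators of $J$ of degree $q+1$.
\item[(b)] No minimal generator of $J$ involves $x_n$.
\item[(c)] Let $\bar I_t$ be the restriction of $I_X$ to a general $\PP^t$, and let $\bar J_t=J\cap\kk[x_0,\ldots,x_t]$. Then $\Gin(\bar I_t)=\bar J_t$ and $\Gin(I_{X_t})=\bar J_t:x_t^\infty$.
\end{itemize}
\end{Thm}

The next lemma replaces \eqref{eq_AH} when no bound on the regularity is available. It is a variant of the generic initial ideal argument in \cite{AH}.

\begin{Lem}\label{lem_lift}
Let $X\subset\PP^n$ be a closed subscheme and let $p,q\ge1$. If $H^1(\cI_{X_t}(q-1))=0$ for all $t$ with $p\le t\le n$, then $\beta_{p,q}(X)=0$.
\end{Lem}

\begin{proof}
The exact sequences
\[0\to\cI_{X_t}(q-1)\to\cI_{X_t}(q)\to\cI_{X_{t-1}}(q)\to0\]
show that $\bar I_t$ and $I_{X_t}$ agree in degree $q$ for $p-1\le t\le n$. So their generic initial ideals agree in degree $q$ as well.

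Suppose $\beta_{p,q}(X)\ne0$. By Theorem \ref{thm_gin} (a) and (b), $J$ has a minimal generator $Tx_t$ with $\deg T=q$ and $p-1\le t=\max(Tx_t)\le n-1$. By Theorem \ref{thm_gin} (c) we have $T\in\Gin(I_{X_t})$. Therefore $T\in\bar J_t\subset J$, which contradicts the minimality of $Tx_t$.
\end{proof}

\section{Rigidity of inscribed simplices and Zariski tangent spaces}\label{sec_rigid}

Let $Y\subset\PP(V)$ be an algebraic set and let $k\ge1$. A \emph{$k$-simplex in $Y$} is a tuple $\mathbf y=(y_0,\ldots,y_k)$ of linearly independent points of $Y$, its \emph{vertices}. For a linear space $\Lambda$ of dimension $k-1$, put
\[F_\Lambda=\{\,k\text{-simplices }\mathbf y\text{ in }Y\ :\ \Lambda\subset\langle y_0,\ldots,y_k\rangle\,\}.\]
This is a locally closed subset of $Y^{k+1}$. The following proposition is the key to all our bounds.

\begin{Prop}[Rigidity]\label{prop_rigid}
Suppose that $\Lambda\not\subset S^kY\cup\TT Y$. Then every $\mathbf y\in F_\Lambda$ with no vertex in $\Lambda$ is an isolated point of $F_\Lambda$.
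\end{Prop}

\begin{proof}
Fix a point $o\in\Lambda\setminus(S^kY\cup\TT Y)$. Suppose that $\mathbf y$ lies on an irreducible curve in $F_\Lambda$, and let $C$ be the smooth projective model of that curve. We get morphisms $y_0,\ldots,y_k:C\to Y$, not all constant. They define a point of $F_\Lambda$ at each point of an open set $C^\circ\subset C$, and they define $\mathbf y$ at some $c_0\in C^\circ$.

\smallskip
\emph{Step 1: the facets have constant directions.} For $c\in C^\circ$ put
\[\Pi(c)=\langle y_0(c),\ldots,y_k(c)\rangle,\qquad \Pi_i(c)=\langle y_l(c):l\ne i\rangle .\]
These maps to Grassmannians extend to all of $C$. The relations
\[\Lambda\subset\Pi(c),\qquad \Pi_i(c)\subset\Pi(c)\cap S^kY,\qquad y_l(c)\in\Pi_i(c)\quad(l\ne i)\]
are closed conditions, so they hold for every $c\in C$. In particular $o\notin\Pi_i(c)$. Hence $\Pi_i(c)$ and $\Lambda$ are distinct hyperplanes of $\Pi(c)$, and $\Pi_i(c)\cap\Lambda$ is a hyperplane of $\Lambda$ that misses $o$. Such hyperplanes form an affine space. Since $C$ is complete,
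\[\Lambda_i:=\Pi_i(c)\cap\Lambda\quad\text{does not depend on }c.\]

We draw two consequences by looking at $c_0$. First, $\bigcap_{l\ne i}\Lambda_l=\{y_i(c_0)\}\cap\Lambda$ is empty. As $y_i(c)$ lies in $\bigcap_{l\ne i}\Pi_l(c)$, we get
\begin{equation}\label{eq_off}
y_i(c)\notin\Lambda\qquad\text{for all }c\in C .
\end{equation}
Second, for $i\ne j$ the set $\Lambda\cap\bigcap_{l\ne i,j}\Lambda_l$ is a single point $p_{ij}$, and
\begin{equation}\label{eq_edge}
\langle y_i(c),y_j(c)\rangle\cap\Lambda=\{p_{ij}\}\qquad\text{for all }c\in C^\circ .
\end{equation}

\smallskip
\emph{Step 2: the simplices are homothetic.} Write $V=V'\oplus\widehat\Lambda$. By \eqref{eq_off}, projection from $\Lambda$ sends all the $y_i(c)$ to one point $u(c)\in\PP(V')$, and $u:C\to\PP(V')$ is a morphism. Let $L=u^*\cO(1)$. Each $y_i$ is then the graph of a section $z_i\in H^0(C,L)\otimes\widehat\Lambda$. Explicitly, if we trivialize $L$ by a local generator $\hat u$ of $L^{-1}\subset V'\otimes\cO_C$, then $y_i$ is represented by the vector
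\[\hat y_i=\hat u+z_i .\]
If $u$ were constant, then $L$ would be trivial, and all $z_i$ and $y_i$ would be constant. So $\deg L>0$.

Trivialize $L$ near $c_0$ and put $\lambda_i=z_i(c_0)-z_0(c_0)$. Then $\lambda_0=0$, and $\lambda_1,\ldots,\lambda_k$ is a basis of $\widehat\Lambda$. By \eqref{eq_edge},
\[z_i-z_j=\tau_{ij}\,(\lambda_i-\lambda_j)\qquad\text{with }0\ne\tau_{ij}\in H^0(C,L).\]
For distinct $i,j\ge1$ this gives $\tau_{i0}\lambda_i-\tau_{j0}\lambda_j=\tau_{ij}(\lambda_i-\lambda_j)$, so $\tau_{i0}=\tau_{j0}$. Thus there is a single nonzero section $\tau$ of $L$ with
\begin{equation}\label{eq_homothety}
\hat y_i=\hat y_0+\tau\lambda_i\qquad(1\le i\le k).
\end{equation}

\smallskip
\emph{Step 3: the simplex collapses.} Since $\deg L>0$, the section $\tau$ vanishes at some $c_1\in C$. Let $f\in I_Y$ be a form. By \eqref{eq_homothety}, in the local ring $\cO_{C,c_1}$ we have
\[0=f(\hat y_0+\tau\lambda_i)-f(\hat y_0)\equiv\tau\cdot df_{\hat y_0}(\lambda_i)\pmod{\tau^2}.\]
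Dividing by $\tau$ and evaluating at $c_1$, we find $df_{\hat y_0(c_1)}(\lambda_i)=0$ for all $i$. Hence $o\in\Lambda\subset\TT_{y_0(c_1)}Y$, which contradicts the choice of $o$.
\end{proof}

We now count conditions.

\begin{Prop}\label{prop_count}
Let $Y\subset\PP(V)=\PP^{n+1}$ be an algebraic set whose components have dimension at least $r=n-e$. Suppose that $S^{k+1}Y\not\subset S^kY\cup\TT Y$ for some $k\ge1$.
\begin{itemize}
\item[(a)] We have $r\le k(e+1-k)$.
\item[(b)] If $Y$ is a variety of dimension $r$ and $k\ge3$, then $r\le k(e+2-2k)+1$.
\end{itemize}
\end{Prop}

\begin{proof}
(a) The complement of $S^kY\cup\TT Y$ is open and meets $S^{k+1}Y$. So it contains a point $o$ in the span of $k+1$ points $y_0,\ldots,y_k$ of $Y$. These points are independent and different from $o$, because $o\notin S^kY$. Choose a hyperplane $\Lambda$ of their span which contains $o$ and none of the $y_i$.

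Let $Y_i$ be a component of $Y$ through $y_i$. Taking spans maps an open neighborhood of $\mathbf y$ in $Y_0\times\cdots\times Y_k$ to the Grassmannian of $k$-planes in $\PP^{n+1}$. The $k$-planes containing $\Lambda$ form a smooth subvariety of codimension $k(n+1-k)$ in this Grassmannian. Hence Proposition \ref{prop_rigid} gives
\[0=\dim_{\mathbf y}F_\Lambda\ge(k+1)r-k(n+1-k)=r-k(e+1-k).\]

(b) When $Y$ is irreducible, Terracini's lemma forces some of the conditions just counted to be redundant. To see this we linearize.

Let $Z$ be the set of pairs $(\mathbf y,\Lambda)$ such that $\mathbf y$ is a $k$-simplex of smooth points of $Y$, $\Lambda$ is a hyperplane of $\Pi=\langle y_0,\ldots,y_k\rangle$ containing no vertex, and $\Lambda\not\subset S^kY\cup\TT Y$. These are open conditions on a projective bundle over the irreducible variety of all $k$-simplices. Together with the first paragraph of the proof, this shows that $Z$ is nonempty, smooth and irreducible. By Proposition \ref{prop_rigid}, the map $\Phi:(\mathbf y,\Lambda)\mapsto\Lambda$ has finite fibers on $Z$. As the characteristic is zero, $d\Phi$ is injective at a general point $(\mathbf y,\Lambda)$, which we now fix.

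Let $T_i\subset V$ be the affine tangent space of $Y$ at $y_i$, and let $A_i$ be its image in $Q=V/\widehat\Pi$. We claim that
\begin{equation}\label{eq_cap}
A_0\cap A_1\cap\cdots\cap A_k=0 .
\end{equation}
Since $\Lambda$ contains no vertex, we may scale representatives $\hat y_i$ so that $\widehat\Lambda$ is spanned by the vectors $\hat y_i-\hat y_0$. Suppose that $v_i\in T_i$ $(0\le i\le k)$ all have the same nonzero image in $Q$. Over $\kk[\varepsilon]/(\varepsilon^2)$, the span of the vectors $\hat y_i+\varepsilon v_i$ contains $\varepsilon\widehat\Pi$. Because $v_i-v_0\in\widehat\Pi$, it also contains each $\hat y_i-\hat y_0$. This gives a nonzero tangent vector to $Z$ along which $\Lambda$ does not move, contrary to the injectivity of $d\Phi$. So \eqref{eq_cap} holds.

Next we compute the dimensions of sums of the $A_i$, using the notation of Lemma \ref{lem_terracini}. Since $S^kY\ne S^{k+1}Y$, we have $s_1<s_2<\cdots<s_{k+1}$. The sum of any $m$ of the $T_i$ has dimension $s_m$. Add to it the other $k+1-m$ vectors $\hat y_j$, one at a time. Before each addition the subspace has dimension at most $s_m+k-m<s_{k+1}$, so it does not contain the cone over $Y$. As $y_j$ is general, each addition raises the dimension by one. Therefore the sum of any $m$ of the $A_i$ has dimension $s_m-m$. For $m=1,2,3$ these dimensions are
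\[r,\qquad r+\delta_2-1,\qquad r+\delta_2+\delta_3-2 .\]

In particular $\dim(A_0\cap A_1)=r-\delta_2+1$. For $i\ge2$, the images of $A_0$ and $A_1$ in $Q/A_i$ each have dimension $\delta_2-1$, and their sum has dimension $\delta_2+\delta_3-2$. So the image of $A_0\cap A_1$ in $Q/A_i$ has dimension at most $\delta_2-\delta_3$. By \eqref{eq_cap}, $A_0\cap A_1$ injects into $\bigoplus_{i=2}^kQ/A_i$. Hence
\begin{equation}\label{eq_key}
r-\delta_2+1\le(k-1)(\delta_2-\delta_3).
\end{equation}

Finally, $\delta_3,\ldots,\delta_k\ge2$ by Lemma \ref{lem_terracini} (b). Also
\[r+\delta_2+\cdots+\delta_k=\dim S^kY\le n,\]
so $\delta_2\le e-2(k-2)$. Now \eqref{eq_key} yields
\[r\le k(\delta_2-2)+1\le k(e+2-2k)+1.\qedhere\]
\end{proof}

\begin{Thm}\label{thm_tangent}
Let $e\ge2$ and let $Y\subset\PP^{n+1}$ be an algebraic set whose components have dimension at least $r=n-e$. Assume either that $r>\mu(e)$, or that $Y$ is a variety of dimension $r>\nu(e)$. Then the Zariski tangent spaces of $Y$ cover its linear span.
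\end{Thm}

\begin{proof}
Suppose that $o\in\langle Y\rangle\setminus\TT Y$, and let $k$ be minimal with $o\in S^{k+1}Y$. Then $k\ge1$ and Proposition \ref{prop_count} applies. Part (a) gives $r\le k(e+1-k)\le\mu(e)$, which settles the first case.

Now let $Y$ be a variety of dimension $r$. If $k\le2$, part (a) gives $r\le2e-2$. If $k\ge3$, part (b) applies. So it suffices to check that
\begin{equation}\label{eq_nu}
\nu(e)=\max\Big\{2e-2,\ \max_{k\ge3}\big(k(e+2-2k)+1\big)\Big\}.
\end{equation}
For $e\le9$ and $k\ge3$ we have
\[(2e-2)-\big(k(e+2-2k)+1\big)=(k-2)(9-e)+(k-3)(2k-5)\ge0 .\]
For $e\ge10$, the function $k(e+2-2k)$ takes its largest value $\lfloor(e+2)^2/8\rfloor$ at an integer nearest to $(e+2)/4$, and this integer is at least $3$. Moreover $k=3$ already contributes $3e-11>2e-2$. This proves \eqref{eq_nu}.
\end{proof}

\section{1-normality, tailing Betti numbers and extremal examples}\label{sec_main}

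We first prove the upper bounds.

\begin{proof}[Proof of Theorem \ref{thm_A} (a), (b)]
Suppose that $s\in H^0(\cO_X(1))$ is not the restriction of a linear form. The sections $x_0,\ldots,x_n,s$ embed $X$ as an algebraic set $Y\subset\PP^{n+1}$. Let $o=(0:\cdots:0:1)$. No linear form vanishing on $Y$ involves the last coordinate, so $o\in\langle Y\rangle$. On the other hand, projection from $o$ restricts to a closed immersion $Y\to\PP^n$. It is therefore injective on each Zariski tangent space, which means that $o\notin\TT Y$. This contradicts Theorem \ref{thm_tangent}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_B} (a), (b)]
Let $p$ be as in the statement, and let $p\le t\le n$. By Bertini's theorem, $X_t\subset\PP^t$ is reduced and its components have codimension at most $e$. In case (a) it is a variety of dimension $t-e>\nu(e)$, and in case (b) we have $t-e>\mu(e)$. So $X_t$ is linearly normal by Theorem \ref{thm_A}. Lemma \ref{lem_lift} with $q=2$ now gives $\beta_{p,2}(X)=0$.
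\end{proof}

All of our examples come from the following criterion.

\begin{Lem}\label{lem_crit}
Let $Y\subset\PP^{n+1}$ be an algebraic set, with coordinates $x_0,\ldots,x_n,s$ and homogeneous coordinate ring $B$. Let $A\subset B$ be the subalgebra generated by $x_0,\ldots,x_n$. Suppose that
\[s\notin A\qquad\text{and}\qquad s\cdot B_1\subset A .\]
Then $A=R/I_X$ for an algebraic set $X\subset\PP^n$ onto which $Y$ projects isomorphically. Moreover $X$ is not linearly normal, and $\beta_{n,2}(X)\ne0$.
\end{Lem}

\begin{proof}
The subspace $A\oplus\kk s$ contains $1$ and is stable under multiplication by $B_1$, so it equals $B$. Thus $A$ and $B$ agree in degrees at least $2$, and $Y\cong X$. The section $s$ of $\cO_X(1)$ is not the restriction of a linear form.

Consider the exact sequence of $R$-modules $0\to A\to B\to\kk(-1)\to0$. The ring $B$ is reduced and the $x_i$ have no common zero on $Y$, so $B$ has positive depth and $\Tor^R_{n+1}(B,\kk)=0$. Hence $\Tor^R_{n+1}(\kk(-1),\kk)=\kk(-n-2)$ injects into $\Tor^R_n(A,\kk)$.
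\end{proof}

Here is the construction of the irreducible examples. Let $H_j=H^0(\PP^m,\cO(j))$, and fix integers $d,c\ge1$. Put
\[V=H_{2d}^*\oplus H_d^{\oplus c}.\]
For $z\in\PP^m$, let $\mathcal S_z\subset V$ consist of the tuples $(\varphi,w_1,\ldots,w_c)$ such that $\varphi$ is a multiple of evaluation at $z$ and $w_1(z)=\cdots=w_c(z)=0$. These subspaces form a vector bundle $\mathcal S$ on $\PP^m$. Let $Y\subset\PP(V)$ be the image of $\PP(\mathcal S)$. A nonzero $\varphi$ determines $z$, so $\PP(\mathcal S)\to Y$ is birational. Thus $Y$ is a variety of dimension $m+c(\dim H_d-1)$.

\begin{Prop}\label{prop_construct}
Let $\lambda\in H_{2d}^*$ and $U=\ker\lambda$. Assume that
\begin{itemize}
\item[(i)] the bilinear form $(g,h)\mapsto\lambda(gh)$ on $H_d$ is nondegenerate;
\item[(ii)] the products of two elements of $U$ span $H_{4d}$.
\end{itemize}
Then the projection from $[\lambda,0,\ldots,0]$ maps $Y$ isomorphically onto a variety $X\subset\PP^n$ of dimension $r$ and codimension $e$, where
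\[r=m+c(\dim H_d-1),\qquad e=\dim H_{2d}-m-2+c .\]
The variety $X$ is not linearly normal, and $\beta_{n,2}(X)\ne0$.
\end{Prop}

\begin{proof}
For $f\in H_{2d}$, let $[f]$ be the linear form $\varphi(f)$ on $V$. By (i) there are bases $(g_j)$ and $(h_i)$ of $H_d$ with $\lambda(g_jh_i)$ equal to $1$ for $i=j$ and to $0$ otherwise. Write $w_a=\sum_iw_{ai}h_i$. Choose $f_0\in H_{2d}$ with $\lambda(f_0)=1$, and put $s=[f_0]$. We apply Lemma \ref{lem_crit}, with $A$ generated by the $w_{ai}$ and by the $[f]$ with $f\in U$.

Restricting to $w_1=\cdots=w_c=0$ shows that $s\notin A$, since $f_0\notin U$. On $Y$, a quadratic expression $\sum[f_l][f'_l]$ depends only on the form $\sum f_lf'_l\in H_{4d}$. So $s\cdot[f]\in A$ for all $f\in H_{2d}$, by (ii). Finally, at a point of $\mathcal S_z$ the form $g_jw_a$ vanishes at $z$. Hence on $Y$ we have
\[0=\varphi(g_jw_a)=\sum_i\,[g_jh_i]\,w_{ai}=s\,w_{aj}+\sum_i\,\big[g_jh_i-\lambda(g_jh_i)f_0\big]\,w_{ai}.\]
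The last sum lies in $A$, so $s\,w_{aj}\in A$. Thus $s\cdot B_1\subset A$ and Lemma \ref{lem_crit} applies. The formula for $e$ follows from $n=\dim V-2$.
\end{proof}

\begin{Ex}[Varieties of dimension $k(e+2-2k)+1$]\label{ex_curve}
Take $m=1$ and $d=k\ge2$, and identify $H_j$ with the polynomials in $t$ of degree at most $j$. Let $\lambda$ extract the coefficient of $t^k$. Then (i) is clear. The space $U$ is spanned by the $t^i$ with $0\le i\le2k$ and $i\ne k$. Multiplying these by $1$ and by $t^{2k}$ gives every monomial of $H_{4k}$ except two, and those are
\[t^k=t\cdot t^{k-1},\qquad t^{3k}=t^{k+1}\cdot t^{2k-1}.\]
So (ii) holds. Proposition \ref{prop_construct} gives a variety with
\[e=2k-2+c,\qquad r=kc+1=k(e+2-2k)+1 .\]
For $k=3$ and $c=6$ this is a $19$-fold in $\PP^{29}$ which is not linearly normal.
\end{Ex}

\begin{Ex}[Varieties with rational singularities]\label{ex_normal}
Take $m\ge2$ and $d=1$, with coordinates $z_0,\ldots,z_m$ on $\PP^m$. Let $\lambda(z_i^2)=1$, and let $\lambda(z_iz_j)=0$ for $i\ne j$. Then (i) is clear, and $U$ is spanned by the $z_iz_j$ and $z_i^2-z_j^2$ with $i\ne j$. A quartic monomial with all exponents at most $2$ is a product of two squarefree quadrics. Modulo such monomials we have, for distinct $i,j,l$,
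\[z_i^3z_j\equiv z_iz_j\,(z_i^2-z_l^2),\qquad z_i^4\equiv(z_i^2-z_j^2)(z_i^2-z_l^2).\]
So (ii) holds. Proposition \ref{prop_construct} gives a variety $X\cong Y$ with
\[e=\binom{m+1}2-1+c,\qquad r=m(c+1).\]

This variety is normal and has rational singularities. To see this, put $\mathcal Q=T_{\PP^m}(-1)^{\oplus c}$, so that $\mathcal S^*=\cO(2)\oplus\mathcal Q$. For $t\ge0$, the bundle $\Sym^t\mathcal S^*$ is the direct sum of the bundles $(\Sym^j\mathcal Q)(2i)$ with $i,j\ge0$ and $i+j=t$. By the Euler sequence, each summand has a left resolution whose $a$-th term is
\[\textstyle\bigwedge^a\kk^c\otimes\Sym^{j-a}\big((H_1^*)^{\oplus c}\big)\otimes\cO(2i-a).\]
We have $H^b(\PP^m,\cO(2i-a))=0$ whenever $b\ge\max(a,1)$. So $\Sym^t\mathcal S^*$ has no higher cohomology, and $\Sym^tV^*\to H^0(\Sym^t\mathcal S^*)$ is surjective. It follows that the resolution $\pi:\PP(\mathcal S)\to Y$ satisfies $\pi_*\cO=\cO_Y$ and $R^b\pi_*\cO=0$ for $b>0$.
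\begin{itemize}
\item[(a)] For $m=2$ we get $e=c+2$ and $r=2e-2$. The construction also makes sense for $c=0$, where it gives the Veronese surface in $\PP^4$. So Zak's bound is attained in every codimension $e\ge2$. Related singular analogues of the Severi varieties arise from degenerate composition algebras; see \cite{LM}.

These varieties are $3$-regular. Indeed $H^1(\cI_X(2))=0$, because $A_2=B_2=H^0(\cO_Y(2))$. Also $H^b(\cO_X(2-b))=H^b(\PP(\mathcal S),\cO(2-b))$. This group vanishes for $b=1,2$ by the computation above. It vanishes for $3\le b\le r$ because the fibers of $\PP(\mathcal S)\to\PP^2$ are projective spaces of dimension $r-2$.
\item[(b)] For $m=3$ we get $r=3e-12$, which exceeds $2e-2$ for every $e\ge11$. Taking $m=\lfloor\sqrt e\rfloor$ gives $r\sim\frac12e^{3/2}$ as $e\to\infty$.
\end{itemize}
\end{Ex}

\begin{Ex}[Algebraic sets of dimension $k(e+1-k)$]\label{ex_linear}
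Let $k\ge2$ and $c\ge1$. Take coordinates $v_i$ and $w_{ia}$, for $0\le i\le k$ and $1\le a\le c$, on $\PP^{n+1}$, so that $n=(k+1)(c+1)-2$. Consider the linear spaces
\[L_i=\{v_l=0\text{ for }l\ne i,\ \ w_{i1}=\cdots=w_{ic}=0\},\qquad L_\infty=\{v_0=\cdots=v_k=0\}.\]
Let $Y$ be $L_0\cup\cdots\cup L_k$, and let $Y'=Y\cup L_\infty$. On both sets we have $v_iw_{ia}=0$, and $v_iv_j=0$ for $i\ne j$.

Put $s=v_0$, and let $A$ be generated by the $w_{ia}$ and the differences $v_i-v_j$. Restricting to the $k+1$ points with $w=0$ shows that $s\notin A$. For distinct $i,j,l$ we have
\[v_i^2=(v_i-v_j)(v_i-v_l),\qquad s\,w_{ia}=(v_0-v_i)\,w_{ia}.\]
So Lemma \ref{lem_crit} applies to both $Y$ and $Y'$. Their images $X,X'\subset\PP^n$ are not linearly normal and have $\beta_{n,2}\ne0$.
\begin{itemize}
\item[(a)] The set $X$ is equidimensional, of codimension $e=k+c-1$ and dimension $kc=k(e+1-k)$.
\item[(b)] The extra component of $X'$ has codimension $k\le e$, and $X'$ is $3$-regular. To see the latter, note that $v_i$ vanishes on every component of $Y'$ except $L_i$. So the coordinate rings fit into an exact sequence
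\[0\to\bigoplus_{i=0}^k\kk[L_i](-1)\to\kk[Y']\to\kk[L_\infty]\to0 .\]
It gives $H^b(\cO_{Y'}(2-b))=0$ for $b\ge1$, and $H^0(\cO_{Y'}(2))=\kk[Y']_2=A_2$.
\end{itemize}
\end{Ex}

\begin{proof}[Proof of Theorem \ref{thm_A} (c) and Theorem \ref{thm_B} (c)]
For varieties with $e\le9$, use Example \ref{ex_normal} (a). For $e\ge10$, use Example \ref{ex_curve}, with $k$ an integer nearest to $(e+2)/4$ and $c=e+2-2k$. In both cases the dimension is $\nu(e)$. For algebraic sets, use Example \ref{ex_linear} (a) with $k=\lceil(e+1)/2\rceil$ and $c=e+1-k$, so that the dimension is $\mu(e)$. None of these sets is linearly normal. Each has $\beta_{n,2}\ne0$, where $n=e+\nu(e)$ or $n=e+\mu(e)$ respectively.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_C}]
The Betti table of $X$ has only the rows $q=0,1,2$. Row $0$ ends by column $e$, since $I_X$ contains at most $e$ independent linear forms. For $t\ge2e$ any two components of $X_t$ meet, so $X_t$ is reduced and connected and $H^1(\cI_{X_t})=0$. By Lemma \ref{lem_lift}, row $1$ ends by column $2e-1$. Both $\nu(e)$ and $\mu(e)$ are at least $e$, so the two bounds follow from Theorem \ref{thm_B}. The first is attained by Example \ref{ex_linear} (b) with $k=\lceil(e+1)/2\rceil$. For $e\le9$ the second is attained by Example \ref{ex_normal} (a).
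\end{proof}

\begin{Remk}
\leavevmode
\begin{itemize}
\item[(a)] The proofs of Proposition \ref{prop_rigid} and Proposition \ref{prop_count} (a) do not use the characteristic, and neither does Example \ref{ex_linear}. So Theorem \ref{thm_A} (b) holds, and is optimal, over every algebraically closed field.
\item[(b)] We have not determined the exact threshold for \emph{normal} varieties when $e\ge10$. Example \ref{ex_normal} and Theorem \ref{thm_A} place its order of growth between $e^{3/2}$ and $e^2$. We also do not know whether a $3$-regular \emph{variety} of codimension $e\ge10$ can have projective dimension greater than $3e-2$.
\end{itemize}
\end{Remk}

\end{document}
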